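\documentclass{article}
\usepackage{amsmath,amssymb}
\title{{\bf Tensor categories of strongly graded modules for a vertex
operator algebra}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{rema}{Remark}[section]
\newtheorem{propo}[rema]{Proposition}
\newtheorem{theo}[rema]{Theorem}
\newtheorem{defi}[rema]{Definition}
\newtheorem{lemma}[rema]{Lemma}
\newtheorem{corol}[rema]{Corollary}
\numberwithin{equation}{section}
\newcommand{\wt}{\mathrm{wt}\,}
\newcommand{\gr}{\mathrm{gr}\,}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lev}{\mathfrak{l}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
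\newcommand{\pf}{\noindent{\it Proof}\hspace{2ex}}
\newcommand{\epf}{\hspace{1em}$\square$\vspace{1em}}

\begin{document}
\maketitle

\begin{abstract}
We construct vertex tensor categories of strongly graded modules for
every simple, strongly finitely generated vertex operator algebra of
CFT type graded by an abelian group. The modules need not be
$C_1$-cofinite or lower bounded. A condition on the associated variety
determines exactly when the category contains all finitely generated
weight modules. We prove Creutzig's conjecture on tensor categories of
weight modules for $\mathfrak{sl}(3)$ and $\mathfrak{sp}(2n)$ at the
admissible levels with denominator $2$, and disprove it for
$\mathfrak{so}(N)$, $N\ge 13$, at every nonintegral admissible level.
\end{abstract}

\section{Introduction}

In this paper we extend the main theorems of the logarithmic tensor
product theory of Huang, Lepowsky and Zhang \cite{HLZ1} to modules with
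a second grading by an arbitrary abelian group. These modules may have
infinite-dimensional $L(0)$-eigenspaces, and their weights may be
unbounded below.

The theory in \cite{HLZ1} and \cite{HLZ2} is formulated for such
``strongly graded'' modules. However, Theorems 7.1 and 7.2 of
\cite{HLZ1}, which produce tensor categories, take the grading group to
be trivial, and their algebraic hypotheses consist of
$C_1$-cofiniteness and several further conditions. After work of many
authors (see, for example, \cite{CY}), Huang \cite{H2} removed the
further conditions: the $C_1$-cofinite grading-restricted generalized
modules for any vertex operator algebra form a vertex tensor category.
McRae and Negron \cite{MN} extended this structure to unions of such
modules. These are the strongest general existence theorems known to us.

Many natural modules lie outside these categories, notably the relaxed
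highest weight modules for affine Lie algebras and their spectral
flows. Yang \cite{Y} derived differential equations in the strongly
graded case from a graded cofiniteness hypothesis. Tensor categories of
weight modules have been constructed for the $\beta\gamma$ system
\cite{AW}, for the algebras $\mathcal{B}_p$ and some related algebras
\cite{CMY2}, and for $L_k(\mathfrak{sl}(2))$ at admissible levels
\cite{C}, in each case from detailed knowledge of the modules. Creutzig
conjectured in the introduction of \cite{C} that the weight modules for
$L_k(\g)$ form a vertex tensor category for every simple Lie algebra
$\g$ and every admissible level $k$.

Let $V$ be a simple, strongly finitely generated vertex operator
algebra of CFT type, graded by an abelian group, and let $U$ be its
subalgebra of degree zero. We prove, with no further hypothesis, that
the finitely generated strongly graded modules whose homogeneous
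components are $C_1$-cofinite over $U$ form a vertex tensor category,
which contains the graded objects of Huang's category (Theorem
\ref{main}). We then determine when cofiniteness is automatic. Let
$\h\subset U$ be a space of weight-one vectors whose zero modes respect
the grading as scalars. All finitely generated weight modules belong to
our category if and only if the degree-zero part of
\[
V/(C_2(V)+\h_{-1}V)
\]
is finite dimensional (Theorem \ref{equiv}). This condition can be read
off from the associated variety, and no classification of modules is
needed. It holds, for example, for the Bershadsky--Polyakov algebras
and all subregular $W$-algebras of type $A$ at nondegenerate admissible
levels.

For affine Lie algebras we find that Creutzig's conjecture is true in
infinitely many cases of higher rank, but false in general. It holds
for $\mathfrak{sl}(3)$ and $\mathfrak{sp}(2n)$ at all admissible levels
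with denominator $2$ (Theorem \ref{yes}). It fails for
$\mathfrak{so}(N)$, $N\ge13$, at all nonintegral admissible levels
(Theorem \ref{no}). We do not decide the other higher-rank cases at
nonintegral levels, and we do not study rigidity.

The passage from $U$ to $V$ uses \cite{H2}, \cite{MN} and the extension
theory of \cite{HKL}, \cite{CKM} and \cite{CMY1}; the strategy of
passing through a subalgebra or coset is that of \cite{CMY2} and
\cite{C}. What is new here is the proof of the necessary cofiniteness,
in Sections 3 and 4. Lemma \ref{key} develops an idea of Miyamoto
\cite{Mi2}, who treated finite cyclic groups acting on $C_2$-cofinite
algebras. Riesen \cite{R} recently proved strong finite generation and
determined the associated variety for orbifolds by arbitrary finite
groups (see also \cite{GS}); for a finite grading group, Theorem
\ref{sfg} is contained in his work. The recursions in Lemma \ref{rec}
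go back to \cite{N}, \cite{H1} and \cite{Mi1}, and Lemma \ref{simple}
is a version for smooth modules of a theorem of Futorny and Tsylke
\cite{FT}.

\section{The setting}

In this section we fix notation and state the results on tensor
categories that we quote. Our terminology follows \cite{HLZ1} and
\cite{LL}. The symbols $x,y,s,t,x_1,x_2,\dots$ are formal variables, and
intertwining operators are allowed to be logarithmic.

{\it Throughout the paper, $A\subset\tilde A$ are abelian groups,
$V=\coprod_{\alpha\in A}V^{(\alpha)}$ is a strongly $A$-graded vertex
operator algebra, and $U=V^{(0)}$.} Thus $\one,\omega\in U$, and the
modes of $V^{(\alpha)}$ have degree $\alpha$. The word {\em degree}
refers to the grading by $A$ or $\tilde A$, and {\em homogeneous} refers
to all the gradings present. An $\tilde A$-graded generalized $V$-module
$W=\coprod W^{(\beta)}_{[n]}$ is {\em strongly graded} if each
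$W^{(\beta)}_{[n]}$ is finite dimensional and $W^{(\beta)}_{[n+j]}=0$
for $j\in\Z$ sufficiently negative. A generalized module is {\em
grading restricted} if its generalized weight spaces are finite
dimensional and the real parts of its weights are bounded below.

For $B=U$ or $V$, let $B_+=\coprod_{n>0}B_{(n)}$. For a weak $B$-module
$W$, let $C_1^B(W)$ be the span of the vectors $a_{-1}w$ with
$a\in B_+$ and $w\in W$. It contains $a_{-n}w$ for all $n\geq 1$. If it
has finite codimension, $W$ is {\em $C_1$-cofinite over $B$}. We write
$R_B=B/C_2(B)$ for Zhu's commutative algebra, where $C_2(B)$ is spanned
by the $a_{-2}b$ and the product is induced by $a_{-1}b$. The {\em
associated variety} $X_B$ is its maximal spectrum.

\begin{defi}{\rm
Let $\cC$ be the category of finitely generated $\tilde A$-graded
generalized $V$-modules $W$ such that each $W^{(\beta)}$ is a
$C_1$-cofinite grading-restricted generalized $U$-module. Morphisms
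preserve degrees, and intertwining operators are grading-compatible.}
\end{defi}

The objects of $\cC$ are strongly graded, and $\cC$ is closed under
finite direct sums and graded quotients.

We call a category of modules a {\em vertex tensor category} if it has
$P(z)$-tensor products, together with the parallel transport, unit,
commutativity and associativity isomorphisms of \cite{HLZ2}, Part VIII.
This includes the convergence of products and iterates of intertwining
operators and the coherence properties, and it yields a braided tensor
category. As in \cite{H2}, closure under submodules or contragredients
is not part of the definition.

Let $\cD_0$ be the category of $C_1$-cofinite grading-restricted
generalized $U$-modules; its objects are finitely generated. Let $\cD$
be the category of generalized $U$-modules that are unions of
submodules in $\cD_0$.

\begin{theo}\label{quoted}
{\rm (a) (\cite{Mi1}; \cite{CMY1}, Corollary 2.12)} Let $\Y$ be an
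intertwining operator of type $\binom{M_3}{M_1\,M_2}$, where $M_1,M_2$
are in $\cD_0$ and $M_3$ is grading restricted or in $\cD$. Then the
coefficients of $\Y$ span an object of $\cD_0$.

{\rm (b) (\cite{H2}, Theorem 1.2; \cite{MN}, Theorem 6.10)} The
categories $\cD_0$ and $\cD$ are vertex tensor categories.

{\rm (c) (\cite{HKL}, \cite{CKM}, \cite{CMY1}; see \cite{MN}, Section
1.2, for the category $\cD$)} If $V$ lies in $\cD$, then the generalized
$V$-modules lying in $\cD$ form a vertex tensor category $\cD_V$.
\end{theo}

We use two standard facts from \cite{LL}. First, the submodule generated
by a vector $w$ is spanned by the vectors $v_nw$. Second, if
$(y-x)^N[Y(u,y),Y(v,x)]=0$ and $y^LY(u,y)w$ is a power series, then
\begin{equation}\label{assoc}
\big(y^L(y-x)^NY(u,y)Y(v,x)w\big)\big|_{y=x+s}
=(x+s)^Ls^NY(Y(u,s)v,x)w .
\end{equation}

A monomial in graded variables is {\em neutral} if it has at least one
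factor and has degree $0$.

\begin{lemma}\label{dickson}
Consider commuting variables, possibly infinitely many, whose degrees
lie in a finite set $\{\alpha_1,\dots,\alpha_d\}\subset A$. For each
$\gamma\in A$ there is an integer $b$ such that every monomial of degree
$\gamma$ is the product of one monomial with at most $b$ factors and
some neutral monomials, each with at most $b$ factors.
\end{lemma}
\pf By Dickson's lemma, the subsets $\{e\,|\,\sum e_i\alpha_i=\gamma\}$
and $\{e\ne0\,|\,\sum e_i\alpha_i=0\}$ of $\N^d$ have finitely many
minimal elements. Subtract one minimal element of the first set, and
then repeatedly subtract minimal elements of the second. \epf

\section{Cofiniteness over the subalgebra of degree zero}

In this section we show that $C_1$-cofiniteness and strong finite
generation pass from $V$ to $U$.

{\it In this section and the next, $V$ is simple, of CFT type (that is,
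$V=\C\one\oplus V_+$), and strongly generated by homogeneous vectors
$u^1,\dots,u^d\in V_+$ of degrees $\alpha_1,\dots,\alpha_d$.}

\begin{lemma}\label{key}
Let $W$ be a generalized $V$-module, and let $w\in W$ and
$v^1,\dots,v^k\in V$ be nonzero and homogeneous. Every coefficient of
$Y(v^1,x_1)\cdots Y(v^k,x_k)w$ whose weight has sufficiently large real
part lies in $C_1^U(W)$.
\end{lemma}
\pf Put $u=v^1$. Since $V$ is simple, $\one$ is in the span of the
vectors $v_nu$. By skew-symmetry there is therefore a homogeneous $u'$,
of degree opposite to that of $u$, such that
\begin{equation}\label{conj}
Y(u,s)u'\in s^{-\Delta}\one+U_+((s)),\qquad \Delta=\wt u+\wt u'.
\end{equation}
Choose such a partner for every $v^j$. Fix an even integer $N$ bounding
the orders of locality among the $v^j$ and their partners (including
each with itself), and the orders of their poles on $w$. Then
\[
m=\prod_{i<j}(x_i-x_j)^N\prod_ix_i^N\;Y(v^1,x_1)\cdots Y(v^k,x_k)w
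\]
lies in $W[[x_1,\dots,x_k]]$ and does not depend on the order of the
vertex operators.

Let $\varphi$ be a linear functional supported on $W_{[n]}$ and
vanishing on $C_1^U(W)$. Then $P=\varphi(m)$ is a homogeneous
polynomial, whose degree, if $P\ne0$, is $n$ plus a constant. Put
$M=2N(k+1)$. We claim that $P$ has degree at most $M$ in each variable.
By symmetry it suffices to treat $x_1$.

Consider
\[
G(y,x)=(y-x)^Ny^Nx^N\prod_i(y-x_i)^N(x-x_i)^N\;
\varphi\big(Y(u,y)Y(u',x)m\big).
\]
By locality and homogeneity, $G$ is a polynomial in
$y,x,x_1,\dots,x_k$. Since $u=v^1$, it is invariant under the
interchange of $y$ and $x_1$. The coefficient of a given monomial in
$x_1,\dots,x_k$ involves only finitely many coefficients of $m$. Apply
(\ref{assoc}) to these with $L$ large, and cancel $(x+s)^L$ in
$\C((x))((s))$. This gives
\[
G(x+s,x)=s^N(x+s)^Nx^N\prod_i(x+s-x_i)^N(x-x_i)^N\;
\varphi\big(Y(Y(u,s)u',x)m\big).
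\]
For $a\in U_+$ the series $\varphi(Y(a,x)m)$ contains only negative
powers of $x$. So by (\ref{conj}), $G(x+s,x)$ has degree at most $M$ in
$x$, and its coefficient of $x^M$ is $s^{N-\Delta}P$. In other words,
\[
(\partial_y+\partial_x)^{M+1}G=0,\qquad
(\partial_y+\partial_x)^{M}G=M!\,(y-x)^{N-\Delta}P .
\]
Interchanging $y$ and $x_1$ in the first equation gives
$(\partial_{x_1}+\partial_x)^{M+1}G=0$. Together with the second, this
yields
\[
(\partial_{x_1}+\partial_x)^{M+1}\big((y-x)^{N-\Delta}P\big)=0 .
\]
The coefficient of $y^{N-\Delta}$ is $\partial_{x_1}^{M+1}P=0$, which
proves the claim.

The total degree of $P$ is thus at most $kM$, a bound independent of
$\varphi$ and $n$. Hence $P=0$ when the real part of $n$ is large. The
polynomial factor in $m$ can be cancelled in the field
$\C((x_1))\cdots((x_k))$, so $\varphi$ vanishes on all the coefficients
in question. Since $C_1^U(W)$ is graded by weights, the lemma follows.
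\epf

\begin{theo}\label{descent}
Every $\tilde A$-graded grading-restricted generalized $V$-module $W$
that is $C_1$-cofinite over $V$ lies in $\cC$. In particular, each
$V^{(\alpha)}$ is $C_1$-cofinite over $U$.
\end{theo}
\pf Let $w^1,\dots,w^l$ be homogeneous vectors spanning $W$ modulo
$C_1^V(W)$; they generate $W$. We use Li's decreasing filtration
\cite{L3}, whose $p$-th term is spanned by the vectors
$v^1_{-1-j_1}\cdots v^r_{-1-j_r}w$ with $j_i\ge0$ and $\sum j_i\ge p$.
It is finite on each weight space. By \cite{L3}, the operation $v_{-1}w$
makes $\gr V$ a commutative algebra, generated by the classes of the
$u^i_{-n}\one$, and makes $\gr W$ a $\gr V$-module generated by
$W/C_2(W)$, and hence by the $w^j$. So $\gr W$ is spanned by the classes
of the vectors
\begin{equation}\label{mono}
u^{i_1}_{-n_1}\cdots u^{i_k}_{-n_k}w^j,\qquad n_1,\dots,n_k\ge1,
\end{equation}
and the order of the factors does not affect the class. If some of the
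factors form a neutral monomial, the class is also represented by a
vector $a_{-1}w$ with $a\in U_+$.

By Lemma \ref{dickson}, $W^{(\beta)}$ is therefore spanned by
$C_1^U(W^{(\beta)})$ and the vectors (\ref{mono}) with $k$ bounded.
These vectors are coefficients of finitely many series of the kind in
Lemma \ref{key}. So $C_1^U(W^{(\beta)})$ contains all weight spaces of
$W^{(\beta)}$ whose weights have large real part. The weights of $W$ lie
in $\bigcup_j(\wt w^j+\N)$, so the remaining weight spaces have finite
total dimension. \epf

\begin{lemma}\label{rec}
Let $\psi\in U^*$, $a\in U_+$ and $c\in\C$ satisfy
$\psi(a_{-1}b)=c\psi(b)$ and $\psi(a_{-n}b)=0$ for all $b\in U$ and
$n\ge2$. For $v\in V^{(\alpha)}$ and $v'\in V^{(-\alpha)}$, put
$F(v,v')=\psi(Y(v,x)v')$. Then
\begin{align*}
F(a_{-1}v,v')&=cF(v,v')+\sum_{j\ge0}x^{-j-1}F(v,a_jv'),\\
F(v,a_{-1}v')&=cF(v,v')-\sum_{j\ge0}(-1)^jx^{-j-1}F(a_jv,v').
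\end{align*}
\end{lemma}
\pf Apply $\psi$ to the iterate formula and to the commutator formula,
respectively. \epf

Each pair on the right has smaller total weight than the pair on the
left. By Theorem \ref{descent} we may choose finitely many homogeneous
vectors $p_i$ spanning $V^{(\alpha)}$ modulo $C_1^U(V^{(\alpha)})$, and
similarly $q_j$ for $V^{(-\alpha)}$. Induction on the total weight then
gives
\begin{equation}\label{reduce}
F(v,v')=\sum_{i,j}g_{ij}(x)F(p_i,q_j),\qquad g_{ij}\in\C[x^{-1}],
\end{equation}
provided that the hypothesis of Lemma \ref{rec} holds for all the
homogeneous $a$ that occur. The $g_{ij}$ depend only on $v$, $v'$ and
the scalars $c$.

\begin{theo}\label{sfg}
The vertex operator algebra $U$ is strongly finitely generated.
\end{theo}
\pf Let $\psi$ be supported on $U_{(n)}$ and vanish on $L(-1)U$ and on
all $a_{-1}b$ with $a,b\in U_+$. We show that $\psi=0$ for large $n$.
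Since $L(-1)U\subset C_2(U)$, this implies that $R_U$ is finitely
generated, which is equivalent to the assertion \cite{L3}.

The hypothesis of Lemma \ref{rec} holds with $c=0$ for all homogeneous
$a\in U_+$ with $\wt a<n$. Let $\alpha$ be one of the nonzero
$\alpha_i$. Then $V^{(\pm\alpha)}\subset V_+$, so (\ref{reduce}) holds
whenever $\wt v+\wt v'\le n$, with $g_{ij}$ independent of $\psi$ and
$n$. We have
\[
F(p_i,q_j)=f_{ij}\,x^{n-\wt p_i-\wt q_j},\qquad
\frac{d}{dx}F(p_i,q_j)=F(L(-1)p_i,q_j),
\]
with $f_{ij}\in\C$. For large $n$, apply (\ref{reduce}) to the last
expression and set $x=1$. The vector $f=(f_{ij})$ then satisfies
$Tf=nf$ for a matrix $T$ independent of $n$ and $\psi$. Hence $f=0$ for
large $n$, and so $F(v,v')=0$ whenever $\wt v+\wt v'\le n$.

The space $U_{(n)}$ is spanned by vectors $u^i_{-j}v'$ with $j\ge1$,
$v'\in V^{(-\alpha_i)}$ and $\wt u^i+\wt v'\le n$. If $\alpha_i\ne0$, we
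have just shown that $\psi$ kills them. If $\alpha_i=0$, it kills them
as soon as $n>\wt u^i$. \epf

\section{Weight modules and the $C_1$-cofiniteness condition}

We now determine when every finitely generated weight module lies in
$\cC$. {\it Fix a subspace $\h\subset U_{(1)}$ such that $h_0$ acts as a
scalar on each $V^{(\alpha)}$ for all $h\in\h$.}

\begin{defi}{\rm
A {\em weight module} is an $\tilde A$-graded weak $V$-module on which,
for all $h\in\h$, the operator $h_0$ is locally finite and the operators
$h_n$, $n>0$, are locally nilpotent. We say that $V$ is {\em
$C_2$-cofinite relative to $\h$} if $(R_V/\h R_V)^{(0)}$ is finite
dimensional.}
\end{defi}

Every strongly graded generalized module is a weight module. The
definition imposes no condition on $L(0)$.

\begin{rema}\label{geom}{\rm
By Lemma \ref{dickson}, $(R_V/\h R_V)^{(0)}$ is a finitely generated
algebra. So $V$ is $C_2$-cofinite relative to $\h$ if and only if every
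element of $R_V^{(0)}$ of positive weight vanishes at the points of
$X_V$ where $\h$ vanishes. For $A=0$ and $\h=0$ this is ordinary
$C_2$-cofiniteness.}
\end{rema}

We need a second filtration. Let $B=U$ or $V$, and let $M$ be a weak
$B$-module generated by $w$. Let $G_pM$ be spanned by $w$ and the
vectors
\[
v^1_{n_1}\cdots v^k_{n_k}w,\qquad v^j\in B_+\mbox{ homogeneous},\quad
n_j\in\Z,\quad \sum_j\wt v^j\le p,
\]
for $p\ge 0$, and let $G_pM=0$ for $p<0$. Each mode $v_n$ induces an
operator $\bar v_n$ on $\gr M$, raising the filtration degree by
$\wt v$. These operators commute, by the commutator formula, and
$\gr M$ is cyclic over them. Hence $\gr M$ is a commutative algebra
$S=S_B(M)$, whose unit is the class of $w$, and we regard the $\bar v_n$
as elements of $S$. By the iterate formula,
\begin{equation}\label{symb}
R_B\longrightarrow S((x)),\qquad
v\mapsto\bar v(x)=\sum_n\bar v_nx^{-n-1}
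\end{equation}
is an algebra homomorphism. In particular, $S$ is generated by the
$\bar v_n$ as $v$ runs through a set of strong generators of $B$. If $M$
is $\tilde A$-graded and $w$ is homogeneous, then $S$ is $A$-graded.

\begin{lemma}\label{nilp}
Suppose that $V$ is $C_2$-cofinite relative to $\h$, and that $w$ spans a
finite-dimensional space under the powers of $h_n$, for each $h\in\h$
and $n\ge0$. Then every neutral monomial in the $\bar u^i_n$ is
nilpotent modulo the ideal $I$ of $S_V(M)$ generated by the $\bar h_n$
with $h\in\h$ and $n<0$.
\end{lemma}
\pf For $n\ge0$, some $h_n^jw$ is a linear combination of lower powers,
so $\bar h_n$ is nilpotent. Thus $\bar h(x)$ vanishes modulo any prime
ideal $\mathfrak p\supset I$. If $\alpha_{i_1}+\dots+\alpha_{i_k}=0$, a
power of $u^{i_1}\cdots u^{i_k}\in R_V$ lies in $\h R_V$. So
$\bar u^{i_1}(x)\cdots\bar u^{i_k}(x)=0$ in the domain
$(S/\mathfrak p)((x))$, and one of the factors vanishes identically.
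Hence $\bar u^{i_1}_{n_1}\cdots\bar u^{i_k}_{n_k}\in\mathfrak p$ for all
$n_1,\dots,n_k$. \epf

\begin{propo}\label{graded}
Suppose that $V$ is $C_2$-cofinite relative to $\h$. If $W$ is a weight
module generated by a homogeneous vector $w$, then each $W^{(\beta)}$ is
a grading-restricted generalized $U$-module.
\end{propo}
\pf Call $\wt v-n-1$ the {\em level} of $v_n$. Make $W[t,t^{-1}]$ a weak
$V$-module by letting $v_n$ act as $t^{\wt v-n-1}v_n$, and let
$\widetilde W$ be the submodule generated by $w$. It is graded by level,
that is, by the power of $t$, and it maps onto $W$. Lemma \ref{nilp}
applies to $S=S_V(\widetilde W)$.

The levels of the nonzero generators $\bar u^i_n$ are bounded below. Fix
$\gamma\in A$. By Lemma \ref{dickson}, a monomial of degree $\gamma$ is
the product of a monomial with at most $b$ factors and of {\em blocks},
that is, neutral monomials with at most $b$ factors. Only finitely many
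nonzero blocks have level $\le0$, and each is nilpotent modulo $I$. So a
monomial that is nonzero modulo $I$ contains a bounded number of such
blocks. Every other block has level at least $1$.

It follows that the levels occurring in $(S/I)^{(\gamma)}$ are bounded
below. Moreover, at a given level the number of factors is bounded, so
only finitely many monomials occur. By induction on the filtration
degree, $S^{(\gamma)}$ is generated by lifts of these monomials as a
module over the polynomial ring in the $\bar h_n$, $n<0$. The generators
of this ring have positive levels, with finitely many at each level.
Therefore each level subspace of $S^{(\gamma)}$ is finite dimensional,
and it is zero for sufficiently negative level. The same is then true of
each $\widetilde W^{(\beta)}$.

The operator $L(0)$ preserves these finite-dimensional subspaces. The
operator acting as $L(0)-\ell$ at level $\ell$ commutes with $V$. It is
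annihilated by a nonzero polynomial on $w$, and hence on all of
$\widetilde W$. So the generalized weights at level $\ell$ lie in
$\ell+E$ for a fixed finite set $E\subset\C$. Thus
$\widetilde W^{(\beta)}$ and its quotient $W^{(\beta)}$ are grading
restricted. \epf

\begin{propo}\label{cofinite}
Under the hypotheses of Proposition \ref{graded}, each $W^{(\beta)}$ is
$C_1$-cofinite over $U$.
\end{propo}
\pf Let $\beta_0$ be the degree of $w$. Then $M=W^{(\beta_0)}$ is the
$U$-module generated by $w$, and $W^{(\beta_0+\alpha)}$ is spanned by
the coefficients of the $U$-intertwining operator obtained by
restricting $Y$ to $V^{(\alpha)}\otimes M$. By Theorems \ref{descent}
and \ref{quoted}(a), it is enough to show that $M$ is $C_1$-cofinite.
Suppose that it is not.

\smallskip
{\it Step 1: a character of $R_U$.} By Theorem \ref{sfg}, $U$ has
homogeneous strong generators $a^1,\dots,a^e\in U_+$. Put $S=S_U(M)$.
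The ideal generated by the $\bar a^i_n$ with $n<0$ lies in
$\gr C_1^U(M)$, so it has infinite codimension. Only finitely many
$\bar a^i_n$ with $n\ge0$ are nonzero. Hence one of these, say $f$, is
not nilpotent. The nonzero algebra $S[f^{-1}]$ has countable dimension,
so its residue fields are $\C$. We thus have a homomorphism $S\to\C$
that does not kill $f$. Composing it with (\ref{symb}), we obtain a
homomorphism
\[
\rho:R_U\longrightarrow\C((x))
\]
such that some $\rho(a^i)$ has a pole.

Let $r>0$ be the maximum over $i$ of the order of the pole of
$\rho(a^i)$ divided by $\wt a^i$. For every homogeneous $a$, the pole of
$\rho(a)$ has order at most $r\,\wt a$. Let $\chi(a)$ be the coefficient
of $x^{-r\,\wt a}$ in $\rho(a)$. Then $\chi:R_U\to\C$ is an algebra
homomorphism, and $\chi(a^i)\ne0$ for some $i$. For $h\in\h$ and
$n\ge0$, the element $\bar h_n$ is nilpotent, so $\rho(h)$ has no pole
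and $\chi(h)=0$. We regard $\chi$ as a functional on $V$, zero on
$V^{(\alpha)}$ for $\alpha\ne0$.

\smallskip
{\it Step 2: for homogeneous $v\in V^{(\alpha)}$ and
$v'\in V^{(-\alpha)}$, the series $\chi(Y(v,s)v')$ is a Laurent
polynomial.} For $N$ large,
\[
H(y,x)=(y-x)^Ny^Nx^NY(v,y)Y(v',x)w
\]
lies in $M[[y,x]]$. Write $s^NY(v,s)v'=\sum_{j\ge0}c_js^j$, where
$c_j\in U$ has weight $j+\delta$ and $\delta=\wt v+\wt v'-N$. By
(\ref{assoc}),
\begin{equation}\label{cluster}
H(x+s,x)=x^N(x+s)^N\sum_{j\ge0}Y(c_j,x)w\,s^j .
\end{equation}
The left-hand side is a power series in $x$ and $s$, so its terms of
total degree $\ell$ involve only powers $s^j$ with $j\le\ell$. By the
right-hand side, their coefficients are linear combinations of modes of
$c_0,\dots,c_\ell$ applied to $w$. They therefore lie in
$G_{\ell+\delta}M$.

Now multiply (\ref{cluster}) by $x^{-N}(x+s)^{-N}$, expanded in
nonnegative powers of $s$, and take the coefficient of $s^jx^{-n-1}$.
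This expresses $(c_j)_nw$ in terms of the coefficients just considered,
with $\ell=j-n-1+2N$. For $n\ge2N$ we get
$(c_j)_nw\in G_{j+\delta-1}M$, so that $(\bar c_j)_n=0$. Thus the pole
of $\rho(c_j)$ has order at most $2N$, {\em independently of $j$}. Hence
$\chi(c_j)=0$ as soon as $r(j+\delta)>2N$.

\smallskip
{\it Step 3: a uniform bound.} Lemma \ref{rec} applies to $\psi=\chi$
and every $a\in U_+$, with $c=\chi(a)$. By (\ref{reduce}) and Step 2,
the degrees in $x$ of the Laurent polynomials $\chi(Y(v,x)v')$ are
bounded above by a constant depending only on $\alpha$. Taking $v=u^i$,
we find an integer $n_0$ such that $\chi$ vanishes on
\[
Z=\sum_{i}\sum_{n>n_0}u^i_{-n}V+\sum_{h\in\h}\sum_{n\ge1}h_{-n}V .
\]

\smallskip
{\it Step 4: the contradiction.} Consider $S_V(V)$, with cyclic vector
$\one$. Here $\bar u^i_n=0$ for $n\ge0$. The subspace $\gr Z$ contains
the ideal $J$ generated by $I$ and the $\bar u^i_{-n}$ with $n>n_0$. The
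algebra $S_V(V)/J$ is generated by finitely many of the $\bar u^i_n$. By
Lemmas \ref{dickson} and \ref{nilp}, its degree-zero part is generated
by finitely many nilpotent elements, and so is finite dimensional.
Therefore $Z\cap U$ has finite codimension in $U$. Being graded by
weights, it contains $U_{(n)}$ for all large $n$. But
$\chi((a^i_{-1})^j\one)=\chi(a^i)^j\ne0$ for some $i$ and all $j$. \epf

\begin{theo}\label{equiv}
The following conditions are equivalent:
\begin{enumerate}
\item $V$ is $C_2$-cofinite relative to $\h$.
\item The finitely generated weight modules are exactly the objects of
$\cC$.
\item $L(0)$ acts locally finitely on every weight module.
\end{enumerate}
\end{theo}
\pf A finitely generated weight module is a quotient of a finite direct
sum of cyclic ones. So 1 implies 2 by Propositions \ref{graded} and
\ref{cofinite}. Clearly 2 implies 3.

Suppose that 1 fails. Then $(R_V/\h R_V)^{(0)}$ has a character $\chi$
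that is nonzero on some homogeneous element of positive weight, and
hence on all its powers. Regard $\chi$ as a functional on $V$ supported
on $U$. It kills $C_2(V)$, so $Y'(v,x)\chi$ is lower truncated for all
$v$, where $Y'$ is the contragredient action on $V^*$. The functionals
with this property form a weak $V$-module \cite{L2}. The submodule $W$
generated by $\chi$ is $A$-graded.

For $h\in\h$, the mode $h_n$ acts on $V^*$ as minus the transpose of
$h_{-n}$, up to an additive constant when $n=0$. Since $h_0U=0$ and
$\chi$ kills $h_{-n}V$ for $n>0$, we have $h_0\chi\in\C\chi$ and
$h_n\chi=0$ for $n>0$. Hence $h_0$ is semisimple on $W$. For $n>0$ we
have
\[
h_n^jv_m\chi=\big((\mathrm{ad}\,h_n)^jv_m\big)\chi .
\]
The operator on the right is a linear combination of modes of vectors of
weight at most $\wt v$, and its level tends to $-\infty$ with $j$. So it
kills $\chi$ for large $j$. Thus $W$ is a weight module. Since $\chi$ is
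nonzero on infinitely many weight spaces, $L(0)$ is not locally finite
on $W$, and 3 fails. \epf

\section{Vertex and braided tensor category structures}

We can now prove the main theorems. In the first of them, $V$ is any
strongly $A$-graded vertex operator algebra. For trivial $\tilde A$ it
reduces to the theorem of \cite{H2} for $V$.

\begin{theo}\label{general}
If each $V^{(\alpha)}$ is $C_1$-cofinite over $U$, then $\cC$ is a vertex
tensor category, and in particular a braided tensor category.
\end{theo}
\pf The algebra $V$ lies in $\cC$, and Theorem \ref{quoted}(c) applies.
Let $W_1,W_2$ be objects of $\cC$. Let $T$ be their $P(z)$-tensor product
in $\cD_V$, with universal intertwining operator $\Y$. The coefficients
of $\Y$ span $T$, since the projection to the quotient by their span
corresponds to the zero intertwining operator.

Let $T^{(\beta)}$ be the span of the coefficients of $\Y$ on the spaces
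$W_1^{(\beta_1)}\otimes W_2^{(\beta_2)}$ with $\beta_1+\beta_2=\beta$. It
lies in $\cD$ by Theorem \ref{quoted}(a). By the commutator formula, the
modes of $V^{(\alpha)}$ map $T^{(\beta)}$ to $T^{(\alpha+\beta)}$. The
external direct sum $\widetilde T=\coprod_\beta T^{(\beta)}$ is therefore
an object of $\cD_V$, and $\Y$ lifts to it. The resulting map
$T\to\widetilde T$ restricts on $T^{(\beta)}$ to the inclusion of that
summand. Hence $T=\coprod_\beta T^{(\beta)}$, and $\Y$ is universal among
grading-compatible intertwining operators.

Choose finite sums $M_i$ of components $W_i^{(\beta)}$ that generate
$W_i$. The coefficients of $\Y$ on $M_1\otimes M_2$ span a graded object
$M$ of $\cD_0$, which has only finitely many nonzero components. We claim
that $M$ generates $T$ over $V$. Let $\Y_0$ be the composite of $\Y$ with
the projection to the quotient by the submodule generated by $M$. If
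$\Y_0(w_1,x)w_2=0$, weak commutativity gives
\[
(x-y)^N\Y_0(w_1,x)Y(v,y)w_2=0
\]
for some $N$. The series is lower truncated in $y$, so the factor
$(x-y)^N$ can be cancelled. Thus $\Y_0$ vanishes on $M_1\otimes W_2$, and
the iterate formula shows that $\Y_0=0$. This proves the claim.

So $T$ is finitely generated. Each $T^{(\beta)}$ is spanned by the
coefficients of the vertex operators on the finitely many nonzero spaces
$V^{(\beta-\gamma)}\otimes M^{(\gamma)}$, and lies in $\cD_0$ by Theorem
\ref{quoted}(a). Therefore $T$ lies in $\cC$ and is the $P(z)$-tensor
product there.

The structure isomorphisms of $\cD_V$ are determined by their values on
tensor products of elements. For example, the associativity isomorphism
matches
\[
(w_1\boxtimes_{P(z_1-z_2)}w_2)\boxtimes_{P(z_2)}w_3\quad\mbox{with}\quad
w_1\boxtimes_{P(z_1)}(w_2\boxtimes_{P(z_2)}w_3).
\]
The weight components of such elements span the modules, and for
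homogeneous $w_i$ the two sides have the same degree. So all the
structure isomorphisms are morphisms in $\cC$. Convergence and coherence
are inherited from $\cD_V$. \epf

Combining this with Theorems \ref{descent} and \ref{equiv}, we obtain:

\begin{theo}\label{main}
Let $V$ be simple, of CFT type and strongly finitely generated.

{\rm (a)} The category $\cC$ is a vertex tensor category. It contains all
$\tilde A$-graded $C_1$-cofinite grading-restricted generalized
$V$-modules.

{\rm (b)} If $V$ is $C_2$-cofinite relative to $\h$, then the category of
all finitely generated weight modules coincides with the category of all
finitely generated strongly graded generalized modules, and it is a
vertex tensor category.
\end{theo}

\begin{corol}
Let $n\ge3$, and let $k$ be an admissible level for $\mathfrak{sl}(n)$
with denominator at least $n-1$. Let $V$ be the simple $W$-algebra
attached to a subregular nilpotent element $f$ and an even good grading,
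graded by the eigenvalues of $h_0$ for its Heisenberg field $h$. Then the
finitely generated weight $V$-modules form a vertex tensor category.
\end{corol}
\pf The algebra $V$ is of CFT type and strongly finitely generated. By
\cite{A1}, the Drinfeld--Sokolov reduction of $L_k(\mathfrak{sl}(n))$ is a
nonzero quotient of the universal $W$-algebra, and its associated variety
lies in the intersection of the Slodowy slice at $f$ with the nilpotent
cone. So $X_V$ lies in this intersection too. It is the surface
$x^+x^-=h^n$, where $x^\pm$ have opposite nonzero degrees \cite{Sl}. Its
functions of degree zero are the polynomials in $h$, so Remark \ref{geom}
applies with $\h=\C h$. \epf

\section{Affine Lie algebras at admissible levels}

{\it In this section $\g$ is a simple Lie algebra with Cartan subalgebra
$\h$ and root lattice $Q$, the level $k$ is admissible, $V=L_k(\g)$,
$A=Q$ and $\tilde A=\h^*$.} We write $a(n)=a\otimes t^n\in\hat\g$, denote
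root vectors by $e_\alpha$ and enveloping algebras by $\cU$, and let the
central element of $\hat\g$ act as $k$.

Let $\cW_k$ be the category of finitely generated strongly graded
generalized $V$-modules on which $h(0)$ acts in degree $\beta$ as
$\beta(h)$. This is the definition of the category of weight modules
given in \cite{C} for $\mathfrak{sl}(2)$. The conjecture of \cite{C}
asserts that $\cW_k$ is always a vertex tensor category. We first
describe its simple objects.

For $\xi$ in the real span of the coroots, define the {\em $\xi$-degree}
of $e_\alpha(n)$ to be $-n-\alpha(\xi)$, and that of $h(n)$ to be $-n$.
Let $\n_\xi$, $\lev_\xi$ and $\n_\xi^-$ be the subalgebras of $\hat\g$ of
negative, zero and positive $\xi$-degree. They depend only on the facet
of $\xi$ for the affine Weyl group. The algebra $\lev_\xi$ is finite
dimensional and reductive, with root system
$\{\alpha\,|\,\alpha(\xi)\in\Z\}$. For a simple $\lev_\xi$-module $M$, let
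$L_\xi(M)$ be the simple graded quotient of the $\hat\g$-module induced
from $M$, with $\n_\xi M=0$. It is a smooth module.

\begin{lemma}\label{ann}
{\rm (a)} There is a subset $I_\xi\subset\cU(\lev_\xi)$ such that
$L_\xi(M)$ is a $V$-module if and only if $I_\xi M=0$.

{\rm (b)} The simple modules $M$ with $I_\xi M=0$ have only finitely many
central characters.

{\rm (c)} If $I_\xi M=0$ and $M$ is the direct sum of finite-dimensional
$\h$-eigenspaces, then $L_\xi(M)$ lies in $\cW_k$.
\end{lemma}
\pf (a) Let $J$ be the maximal ideal of the universal affine vertex
algebra. A mode of $J$ of $\xi$-degree zero, applied to the generator of
the smooth module $\cU(\hat\g)/\cU(\hat\g)\n_\xi$, gives an element of
$\cU(\lev_\xi)$, through which that mode acts on $M$. Let $I_\xi$ be the
set of these elements. By the commutator formula, the submodule
$J\cdot L_\xi(M)$ is generated over $\cU(\n^-_\xi)$ by the modes of $J$
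applied to $M$. Its part of $\xi$-degree zero is therefore spanned by
$I_\xi M$. Since $L_\xi(M)$ is simple, this submodule is zero if and only
if $I_\xi M=0$.

(b) Twisting by the Weyl group or by spectral flow preserves the class of
$V$-modules \cite{L1}. So we may assume that $\xi$ lies in the closed
fundamental alcove. By Duflo's theorem \cite{D}, $M$ has the same
annihilator as some simple highest weight $\lev_\xi$-module $M_1$. By
(a), the simple highest weight $\hat\g$-module $L_\xi(M_1)$ is a
$V$-module. There are only finitely many of these \cite{A2}.

(c) Only finitely many $\xi$-degrees lie below any bound. The part of
$L_\xi(M)$ of a given $\xi$-degree is a quotient of the tensor product of
$M$ with a finite-dimensional $\h$-module. The operator $L(0)-\xi(0)$
differs from the $\xi$-degree by an endomorphism of the simple module
$L_\xi(M)$, hence by a scalar. So $L_\xi(M)$ is strongly graded. \epf

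\begin{lemma}\label{simple}
Every simple module $W$ in $\cW_k$ has the form $L_\xi(M)$, where $M$ is
the direct sum of finite-dimensional $\h$-eigenspaces. If all
$e_\alpha(n)$ with $n>n_0\ge0$ are locally nilpotent on $W$, then $\xi$
can be chosen with $|\xi|\le cn_0$, where $c$ depends only on $\g$.
\end{lemma}
\pf Each $e_\alpha(n)$ is locally ad-nilpotent, so it is either injective
or locally nilpotent on $W$. For large $n$ it kills a generator and is
locally nilpotent. Let $f(\alpha)$ be the largest $n$ for which it is
injective, for those roots $\alpha$ for which there is such an $n$.

If $\sum c_\alpha\alpha=0$ with $c_\alpha\in\N$, then
$\sum c_\alpha f(\alpha)\le0$. Otherwise
$\prod e_\alpha(f(\alpha))^{c_\alpha}$ would be an injective operator
preserving each $W^{(\beta)}$ and lowering weights. By Farkas' lemma, the
inequalities $\alpha(\xi)\le-f(\alpha)$ have a common solution $\xi$. The
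origin violates each of them by at most $n_0$, so Hoffman's bound
\cite{Ho} provides a solution with $|\xi|\le cn_0$.

All the vectors $e_\alpha(n)$ and $h(n)$ in $\n_\xi$ are now locally
nilpotent on $W$. A given homogeneous $w\ne0$ is killed by the ideal of
$\n_\xi$ spanned by the elements of sufficiently negative $\xi$-degree,
and this ideal has finite codimension. By the Poincar\'e--Birkhoff--Witt
theorem, $\cU(\n_\xi)w$ is finite dimensional. A homogeneous vector
$w_0\ne 0$ in it of least $\xi$-degree is killed by $\n_\xi$. Since $W$
is simple, $M=\cU(\lev_\xi)w_0$ is simple and $W=L_\xi(M)$. In $M$ the
$\h$-eigenvalue determines the generalized $L(0)$-eigenvalue, so the
$\h$-eigenspaces are finite dimensional. \epf

We recall the structure of such a module $M$. By Fernando's theorem
\cite{F}, $\lev_\xi$ has a parabolic subalgebra $\m\oplus\mathfrak u$,
with $\h\subset\m$, such that $M$ is the simple quotient of the module
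induced from the $\m$-module $M^{\mathfrak u}$, and this module is simple
and {\em cuspidal}: all root vectors of $\m$ act injectively. Moreover,
every simple ideal of $\m$ is of type $A$ or $C$. The central character
of $M$ determines that of $M^{\mathfrak u}$ up to finitely many
possibilities. By Mathieu's classification \cite{Ma}, only finitely many
simple cuspidal $\m$-modules with finite-dimensional $\h$-eigenspaces
have a given central character and $\h$-eigenvalues in a given coset of
the root lattice of $\m$.

\begin{propo}\label{length}
Every object $W$ of $\cW_k$ has finite length. Hence $\cW_k$ is abelian
and closed under contragredients.
\end{propo}
\pf The degrees of $W$ lie in finitely many cosets of $Q$. There is an
$n_0$ such that all $e_\alpha(n)$ with $n>n_0$ kill a set of generators,
and so are locally nilpotent on every subquotient. By Lemma \ref{simple},
the simple subquotients have the form $L_\xi(M)$ with $\xi$ in finitely
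many facets. Lemma \ref{ann}(b) leaves finitely many central characters
for $M^{\mathfrak u}$. A coset of $Q$, together with the action of the
center of $\m$, leaves finitely many cosets of the root lattice of $\m$.
So $W$ has only finitely many simple subquotients up to isomorphism.
Choose for each of them a pair $(\beta,n)$ at which it is nonzero. The
length of any chain of submodules of $W$ is at most the sum of the
corresponding numbers $\dim W^{(\beta)}_{[n]}$. \epf

\begin{theo}\label{yes}
The category $\cW_k$ is an abelian vertex tensor category, closed under
contragredients, in each of the following cases:
\begin{enumerate}
\item $\g=\mathfrak{sl}(3)$ and $k\in-\frac32+\N$;
\item $\g=\mathfrak{sp}(2n)$, $n\ge2$, and $k\in-\frac12+\N$.
\end{enumerate}
\end{theo}
\pf These are the admissible levels with denominator $2$. By \cite{A1},
$X_V\subset\g$ is given in the first case by $(\mathrm{ad}\,a)^4=0$. In
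the second case it is given by $\pi(a)^2=0$, where $\pi$ is the
nontrivial summand of $\Lambda^2\C^{2n}$. In both cases $X_V$ consists of
the elements of rank at most one in the defining representation.

Let $a\in X_V$ be orthogonal to $\h$. For $\mathfrak{sl}(3)$, write
$a=vw^T$. The diagonal of $a$ vanishes, so $v$ and $w$ have disjoint
supports. For $\mathfrak{sp}(2n)$, the element $a$ corresponds to
$v^2\in S^2\C^{2n}$, where $v_iv_{-i}=0$ for all $i$ in a symplectic
weight basis. In either case a one-parameter subgroup of the maximal
torus contracts $a$ to $0$. Therefore every torus-invariant polynomial
without constant term vanishes at $a$.

By Remark \ref{geom} and Theorem \ref{main}(b), $\cW_k$ is a full
subcategory of the vertex tensor category $\cC$. It is closed under
tensor products, because
\[
h(0)\Y(w_1,x)w_2=\Y(h(0)w_1,x)w_2+\Y(w_1,x)h(0)w_2 .
\]
The other assertions are Proposition \ref{length}. \epf

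\begin{rema}{\rm
The same proof recovers the theorem of \cite{C} for $\mathfrak{sl}(2)$.
Apart from this case and the integral levels, it cannot be applied more
widely. Indeed, $X_V$ is the closure of a nilpotent orbit $\mathbb O$
\cite{A1}. If $V$ is $C_2$-cofinite relative to $\h$, the
Hilbert--Mumford criterion places $X_V\cap\h^\perp$ in the union of the
nilradicals of the Borel subalgebras containing $\h$. Each of these meets
$X_V$ in dimension at most $\frac12\dim\mathbb O$ \cite{Sp}. So
$\dim\mathbb O\le2\dim\h$. A nonzero orbit satisfies this inequality only
if it is the minimal orbit in type $A$ or $C$.}
\end{rema}

Finally we show that the conjecture is false in general.

\begin{theo}\label{no}
Let $\g=\mathfrak{so}(N)$ with $N\ge13$, and let $k\notin\N$ be
admissible. Then $\cW_k$ has no monoidal structure with unit $V$ whose
product is the $P(z)$-tensor product bifunctor in $\cW_k$. In particular,
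$\cW_k$ is not a vertex tensor category.
\end{theo}
\pf Let $\Sigma$ be the set of $\mu\in\h^*$ for which some nonzero object
of $\cW_k$ has all its degrees in $\mu+Q$. Passing to a quotient, we may
always take this object to be simple.

\smallskip
{\it Step 1: $\Sigma\ne\h^*$.} Consider a simple object $L_\xi(M)$, with
$\m$ as above. Suppose that the roots of $\m$ span $\h^*$. Then
$\m=\lev_\xi$, and the roots with $\alpha(\xi)\in\Z$ span $\h^*$. This
forces all the standard coordinates of $\xi$ to lie in $\frac12\Z$. The
semisimple part of $\m$ is then
$\mathfrak{so}(2j)\oplus\mathfrak{so}(N-2j)$ for some $j$. Since
$N\ge13$, one summand is $\mathfrak{so}(l)$ with $l\ge7$, which is not of
type $A$ or $C$. This contradicts Fernando's theorem.

Hence the roots of $\m$ vanish on some nonzero $h\in\h$, which we fix for
each $\m$. The element $h(0)$ is central in $\m$. By Lemma \ref{ann}(b),
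it acts on $M^{\mathfrak u}$ by one of finitely many scalars. There are
countably many facets, finitely many $\m$ for each facet, and countably
many elements of $Q$. So $\Sigma$ is contained in a countable union of
affine hyperplanes.

\smallskip
{\it Step 2: $\Sigma$ contains $\C\alpha$ for every long root $\alpha$.}
Let $\theta$ be the highest root, and take $\xi$ in the interior of the
wall $\theta(\xi)=1$ of the fundamental alcove. The semisimple part of
$\lev_\xi$ is the copy of $\mathfrak{sl}(2)$ generated by $e_\theta(-1)$
and $e_{-\theta}(1)$. We have $V=L_\xi(M_0)$ with
$M_0=\cU(\lev_\xi)\one$. The highest weight of $M_0$ for this
$\mathfrak{sl}(2)$ is $k\notin\N$. So $M_0$ is a simple Verma module, and
its annihilator is generated by the kernel of its central character.

For each $\nu\in\C$ there is a simple $\lev_\xi$-module $M_\nu$ with the
same central character, which is a sum of one-dimensional
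$\h$-eigenspaces and has the eigenvalue $\nu\theta$. By Lemma
\ref{ann}(a) and (c), $L_\xi(M_\nu)$ lies in $\cW_k$. Thus
$\C\theta\subset\Sigma$. Twisting by the Weyl group gives the other long
roots.

\smallskip
{\it Step 3: if the monoidal structure exists, then
$\Sigma+\Sigma\subset\Sigma$.} Let $W_1,W_2$ be simple objects with
degrees in $\mu_1+Q$ and $\mu_2+Q$. The contragredient $W_2'$ lies in
$\cW_k$. Since $V\cong V'$, the symmetries of intertwining operators
(\cite{HLZ1}, Section 3) turn the vertex operator map of $W_2$ into a
nonzero intertwining operator of type $\binom{V}{W_2\,W_2'}$. As $V$ is
simple, the corresponding morphism $\epsilon:W_2\boxtimes W_2'\to V$ is
surjective.

An intertwining operator defined on $W_1\otimes V$ is zero if its
pullback along $\epsilon$ is zero. So $1\boxtimes\epsilon$ is an
epimorphism, and we obtain an epimorphism
\[
(W_1\boxtimes W_2)\boxtimes W_2'\cong W_1\boxtimes(W_2\boxtimes W_2')
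\longrightarrow W_1\boxtimes V\cong W_1 .
\]
Hence $W_1\boxtimes W_2\ne0$. The universal intertwining operator is
therefore nonzero, and its coefficients lie in the direct summand of
$W_1\boxtimes W_2$ with degrees in $\mu_1+\mu_2+Q$. Thus
$\mu_1+\mu_2\in\Sigma$.

\smallskip
The long roots span $\h^*$. So Steps 2 and 3 would give $\Sigma=\h^*$,
contradicting Step 1. \epf

\end{document}
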